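\documentclass[12pt,oneside]{amsart}
\usepackage{amsfonts,amsthm,amssymb,amsmath}

\title{A sharp degree theorem in non-positive curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{Lem}{Lemma}[section]
\newtheorem{Thm}[Lem]{Theorem}
\newtheorem{Cor}[Lem]{Corollary}
\theoremstyle{definition}
\newtheorem*{Def}{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Isom}{Isom}
\newcommand{\HH}{\mathcal H}
\newcommand{\MM}{\mathcal M}
\newcommand{\BB}{\mathcal B}

\begin{document}

\begin{abstract}
We show that a map $f:N\to M$ of closed Riemannian $n$-manifolds which lengthens no free homotopy class satisfies $|\deg f|\Vol(M)\leq \Vol(N)$, with equality only for Riemannian coverings. Here $N$ is arbitrary, and $M$ either has sufficiently pinched negative curvature or is locally symmetric of complex type, of any rank. This proves the Burns--Katok conjecture on the marked length spectrum for sufficiently pinched manifolds of every dimension, and it gives new minimal fillings. We also obtain the inequality on a $C^0$-neighborhood of every negatively curved metric.
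\end{abstract}

\maketitle

\section{Introduction}

Lafont and Schmidt \cite{LS} used the barycenter method to prove that a closed locally symmetric space $M$ of non-compact type has positive simplicial volume. Their first application was a degree theorem in the spirit of Connell and Farb \cite{CF1}: every map $f:N\to M$ satisfies $\deg f\leq C\Vol(N)/\Vol(M)$, where $C$ depends on the two universal covers. One would like to take $C=1$, since the case of equality should then force $f$ to be a Riemannian covering. The barycenter method achieves this for locally symmetric spaces of rank one \cite{BCG}, but its Jacobian estimate uses the exact form of their curvature tensor.

The metric on $N$ has to be normalized in some way. We do so by asking that $f$ be {\it short}, meaning that it does not increase the minimal length of any free homotopy class of loops. For homotopy equivalences in negative curvature, the resulting inequality was conjectured by Croke, Dairbekov and Sharafutdinov \cite{CDS}. Together with its equality case, it contains the conjecture of Burns and Katok \cite{BK} that a negatively curved metric is determined by its marked length spectrum. Setting $\epsilon_n=10^{-5}n^{-3/2}$, we prove:

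\vskip 10pt

\noindent{\bf Main Theorem:} Let $M^n$ be a closed Riemannian manifold whose universal cover $X$ satisfies one of the following:
\begin{enumerate}
\item[(a)] after rescaling, its sectional curvatures lie in $[-(1+\epsilon_n)^2,-1]$;
\item[(b)] it is a product of symmetric spaces, each of which is $G/K$ with $G$ a complex simple Lie group, or $SL_m(\mathbb H)/Sp(m)$, or a real hyperbolic space.
\end{enumerate}
Then every short map $f:N^n\to M^n$, from any closed Riemannian manifold, satisfies
$$|\deg f|\cdot \Vol(M)\leq \Vol(N).$$
Equality holds if and only if $f$ is homotopic to a Riemannian covering.

\vskip 10pt

In particular, {\it a closed negatively curved manifold with the same marked length spectrum as a manifold of type (a) is isometric to it} (Corollary \ref{mls}). Condition (a) involves no derivatives of the curvature and no nearby hyperbolic metric. In every dimension $n\geq 4$ it is satisfied by manifolds of Gromov and Thurston \cite{GT}, which carry no locally symmetric metric.

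The earlier results that we know of are as follows. For surfaces, the Burns--Katok conjecture is a theorem of Otal \cite{Ot} and Croke \cite{Cr}, and the inequality is due to Croke and Dairbekov \cite{CD}. In higher dimensions, the entropy theorem of Besson, Courtois and Gallot \cite{BCG} gives the inequality for locally symmetric spaces of rank one, and Hamenst\"adt \cite{Ha} deduced the conjecture for these spaces. The entropy theorem extends to certain products of rank one spaces \cite{CF2}, \cite{Me}. Guillarmou and Lefeuvre \cite{GL} proved both statements for pairs of metrics that are close together with several derivatives. Theorem \ref{local} shows that $C^0$-closeness suffices for the inequality and its equality case, without any pinching.

Our approach goes back to Gromov \cite{Gr}, and was developed by Burago and Ivanov \cite{BI1}, \cite{BI2}. One maps the universal cover of $N$ to a space of bounded functions, and then projects to $X$ without increasing volume. What is new here is the projection, which is not a barycenter. In case (a) we use a logarithmic Steiner point of a convex body in the tangent space. Its derivative is at least the identity in constant curvature, and it depends on the metric only through the Hessians of Busemann functions. In case (b) we pass through the positive Hermitian forms on a large representation. The ingredients are familiar from other settings: Steiner points are a classical tool for extending Lipschitz maps, and our Hermitian forms are a version of Donaldson's map Hilb \cite{Do}.

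\section{Background}

Manifolds are connected, oriented, and of dimension $n\geq 2$. We write $o$ for a basepoint of $X$, and $d_x$ for the function $d(x,\cdot)$. The norm of a linear map is its Hilbert--Schmidt norm, and the norm of a function is its supremum norm.

\subsection{Lengths and distances}

\begin{Def}
For $\gamma\in\pi_1(M)$, let $\ell_M(\gamma)$ be the infimum of the lengths of the loops freely homotopic to $\gamma$. The function $\ell_M$ is the {\it marked length spectrum}. A continuous map $f:N\to M$ is {\it short} if $\ell_M(f_*\gamma)\leq \ell_N(\gamma)$ for all $\gamma\in \pi_1(N)$.
\end{Def}

The next lemma is standard.

\begin{Lem}\label{coarse}
Let $M$ be closed, and either negatively curved or locally symmetric of non-compact type. If $f:N\to M$ is short, $N$ is closed, and $\deg f\neq 0$, then there is a constant $C$ such that the lift $\tilde f:\tilde N\to X$ satisfies
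$$d(\tilde fz,\tilde fz')\leq d(z,z')+C\qquad (z,z'\in \tilde N).$$
\end{Lem}

\begin{proof}
The group $\Gamma=f_*\pi_1(N)$ has finite index in $\pi_1(M)$. There are a finite set $S\subset\Gamma$ and a constant $C_1$ such that
\begin{equation}\label{ams}
d(o,\gamma o)\leq \max_{\beta\in S}\ell_M(\gamma\beta)+C_1\qquad(\gamma\in\Gamma).
\end{equation}
For Zariski dense subgroups of semisimple groups, (\ref{ams}) is a theorem of Abels, Margulis and Soifer \cite{AMS} and Benoist \cite{Be}. By Borel's density theorem, this covers the locally symmetric case. In negative curvature, $\ell_M(\gamma)$ differs by a bounded amount from $d(o,\gamma o)-2(\gamma o|\gamma^{-1}o)_o$, where $(\cdot|\cdot)_o$ is the Gromov product. For each pair $\xi,\eta\in\partial X$ there is $\beta\in\Gamma$ with $\beta\xi\neq\eta$. By compactness, finitely many $\beta$ suffice to keep the Gromov product for some $\gamma\beta$ bounded, and (\ref{ams}) follows.

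Now lift $S$ to $\pi_1(N)$ and fix $z_0\in\tilde N$. As $f$ is short, (\ref{ams}) gives $d(o,(f_*\gamma)o)\leq d(z_0,\gamma z_0)+C_2$ for all $\gamma\in\pi_1(N)$. The lemma follows because $N$ is compact.
\end{proof}

The equality cases rest on the Riemannian version of Reshetnyak's theorem \cite{KMS}:

\begin{Thm}\label{resh}
A locally Lipschitz map between Riemannian $n$-manifolds, whose differential is almost everywhere an orientation preserving isometry, is a smooth local isometry.
\end{Thm}

\subsection{Gromov's approach}

Let $\HH(X)$ be the set of functions $h:X\to\mathbb R$ such that $h-d_o$ is bounded and
$$h(x)+h(x')\geq d(x,x')\qquad(x,x'\in X).$$
We give it the metric $\|h-h'\|$. It contains the functions $d_x$, and $\Isom(X)$ acts on it by isometries.

Suppose that $Y$ is a non-empty subset of a metric space $Z$, and that $j:Y\to X$ satisfies $d(jy,jy')\leq d(y,y')+C$. For $z\in Z$, set
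\begin{equation}\label{ext}
h_z(x)=\frac C2+\inf_{y\in Y}\big(d(z,y)+d(jy,x)\big).
\end{equation}
By the triangle inequality, $z\mapsto h_z$ is a $1$-Lipschitz map $Z\to\HH(X)$, and $\|h_y-d_{jy}\|\leq C/2$ for $y\in Y$. The problem is to get back from $\HH(X)$ to $X$.

\begin{Thm}\label{formal}
Let $M$ and $X$ be as in the Main Theorem. Call a map $c:\HH(X)\to X$ a {\it center} if it has the following four properties:
\begin{enumerate}
\item $c$ is equivariant for a finite index subgroup of $\Isom(X)$,
\item $c(d_x)=x$ for all $x\in X$,
\item $c$ is locally Lipschitz,
\item if $z\mapsto h_z$ is a $1$-Lipschitz map from a Riemannian $n$-manifold to $\HH(X)$, and $F(z)=c(h_z)$, then at almost every point $|\Jac F|\leq 1$, with equality only if $dF$ is an isometry.
\end{enumerate}
If $X$ has a center, then the Main Theorem holds for $M$.
\end{Thm}

\begin{proof}
We may assume that $\deg f>0$. The inequality is unchanged on passing to finite covers, so we first suppose that $c$ is $\pi_1(M)$-equivariant. By Lemma \ref{coarse}, we can apply (\ref{ext}) with $Y=Z=\tilde N$ and $j=\tilde f$. The map $F(z)=c(h_z)$ is equivariant and locally Lipschitz. It descends to a map $N\to M$ which is homotopic to $f$ along geodesics. Hence
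$$\deg f\cdot\Vol(M)=\int_N\Jac F\leq \Vol(N).$$
If equality holds, then $dF$ is almost everywhere an orientation preserving isometry. By Theorem \ref{resh} and completeness, $F:\tilde N\to X$ is an isometry.

If we had to pass to a finite cover, $F$ is still at bounded distance from $\tilde f$. For each $\gamma\in\pi_1(N)$, the isometries $F\gamma F^{-1}$ and $f_*\gamma$ are then a bounded distance apart. They coincide, as $X$ has no Euclidean factor. So $F$ descends to a Riemannian covering $N\to M$ homotopic to $f$. Conversely, Riemannian coverings give equality.
\end{proof}

Property (2) will only be needed for the application to fillings.

\subsection{Spaces of non-positive curvature}

We fix the following notation.

\begin{itemize}
\item For $\xi\in\partial X$, $b_\xi$ is the Busemann function with $b_\xi(o)=0$. It is $C^2$, and its gradient $u_\xi$ is a unit vector field. For each $x$, the map $\xi\mapsto u_\xi(x)$ is a homeomorphism onto the unit sphere $S_xX$.

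\item For $u=u_\xi(x)$, $U_u$ is the Hessian of $b_\xi$ at $x$, viewed as a symmetric operator. It kills $u$. If the curvatures lie in $[-(1+\epsilon)^2,-1]$, its eigenvalues on $u^\perp$ lie in $[1,1+\epsilon]$ (see \cite{HI}).

\item For $h\in\HH(X)$, we set $\varphi_h(\xi)=\sup_{y\in X}\big(b_\xi(y)-h(y)\big)$. This function is bounded and lower semicontinuous, and
$$\varphi_{d_x}(\xi)=b_\xi(x),\qquad \|\varphi_h-\varphi_{h'}\|\leq\|h-h'\|.$$
The difference $b_\xi(x)-\varphi_h(\xi)$ does not depend on $o$.

\item $\nu$ is the uniform probability measure on a unit sphere $S^{n-1}$, and $v\otimes p$ is the linear map $w\mapsto\langle p,w\rangle v$.
\end{itemize}

The functions $\sqrt n\,v_i$ are orthonormal in $L^2(\nu)$. So for any map $p$ from $S^{n-1}$ to a Euclidean space, Bessel's inequality gives
\begin{equation}\label{bessel}
\Big\|\,n\int v\otimes p(v)\,d\nu(v)\Big\|^2\leq n\int|p|^2\,d\nu .
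\end{equation}

We also need Dress's retraction onto the injective hull, and the fact that the injective hull of a hyperbolic space stays close to it. Both can be found in \cite{La}. We recall the proof in order to fix the constant.

\begin{Thm}\label{hull}
If $X$ has curvature $\leq -1$, there is an $\Isom(X)$-equivariant $1$-Lipschitz self-map $h\mapsto\bar h$ of $\HH(X)$, fixing every $d_x$, such that each $\bar h$ satisfies $\|\bar h-d_{x_0}\|\leq 1.4$ for some $x_0\in X$.
\end{Thm}

\begin{proof}
Put $h^*(x)=\sup_{x'}(d(x,x')-h(x'))$. Then $h^*\leq h$, and $h\mapsto (h+h^*)/2$ is a $1$-Lipschitz self-map of $\HH(X)$ fixing every $d_x$. The iterates of $h$ decrease to a function $\bar h\in\HH(X)$ with $\bar h^*=\bar h$.

Choose $y,y'$ with $\bar h(y)+\bar h(y')\leq d(y,y')+0.01$. Choose $x_0\in[y,y']$ with $d(x_0,y)\leq \bar h(y)$ and $d(x_0,y')\leq\bar h(y')$. The four point inequality in CAT$(-1)$ spaces \cite{NS} gives, for every $x$,
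\begin{align*}
d(x_0,x)+d(y,y')&\leq\max\{d(x_0,y)+d(x,y'),\,d(x_0,y')+d(x,y)\}+2\log 2\\
&\leq \bar h(x)+\bar h(y)+\bar h(y')+2\log 2 .
\end{align*}
Thus $d_{x_0}\leq\bar h+1.4$. Applying the order reversing map $*$ gives $d_{x_0}\geq \bar h-1.4$.
\end{proof}

\section{Proof of the Main Theorem}

We begin by reducing case (b) to a single factor. Consider the following variant of property (4):

\begin{enumerate}
\item[($4'$)] if $z\mapsto h_z$ is a $1$-Lipschitz map from a Riemannian manifold of any dimension to $\HH(X)$, and $F(z)=c(h_z)$, then $\|dF\|^2\leq\dim X$ almost everywhere.
\end{enumerate}

It implies (4), by the arithmetic-geometric mean inequality. It also passes to products. Indeed, let $X=\prod X_i$ and $h\in\HH(X)$, and define $h_i\in \HH(X_i)$ by taking the infimum of $h$ on each fiber of $X\to X_i$. The map $h\mapsto h_i$ is $1$-Lipschitz and sends $d_x$ to $d_{x_i}$. If each $X_i$ has a center $c_i$ satisfying ($4'$), then $c(h)=(c_i(h_i))_i$ is a center for $X$ satisfying ($4'$).

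The existence of a center is unaffected by rescaling. By Theorem \ref{formal}, it therefore remains to prove two claims.

\vskip 5pt

\noindent{\bf Claim 1:} A complete simply connected $n$-manifold $X$ with curvatures in $[-(1+\epsilon_n)^2,-1]$ has a center. In constant curvature, this center satisfies ($4'$).

\vskip 5pt

\noindent{\bf Claim 2:} Let $X=G/K$, where $G$ is a complex simple Lie group or $SL_m(\mathbb H)$. Then $X$ has a center satisfying ($4'$).

\subsection{Pinched manifolds}

We first isolate the linear algebra. It says that a gain in the radial direction outweighs a transverse error of the order of its square root.

\begin{Lem}\label{det}
Let $T\geq 1$, and let $m(v)=(1+a(v))v+r(v)$ be a measurable map $S^{n-1}\to\mathbb R^n$ with
\begin{equation}\label{cond}
0\leq a\leq T,\qquad \langle r(v),v\rangle\geq 0,\qquad |r|^2\leq \frac{a}{16nT}.
\end{equation}
Then $\MM=n\int v\otimes m(v)\,d\nu$ satisfies $\langle\MM w,w\rangle\geq\frac12|w|^2$ for all $w$. Moreover $\det\MM\geq1$, with equality only if $\MM=I$.
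\end{Lem}

\begin{proof}
Write $\MM=I+P+R$, where $P=n\int a\,v\otimes v\,d\nu$ and $R=n\int v\otimes r\,d\nu$. We have $0\leq P\leq TI$ and $\tr R\geq0$. By (\ref{bessel}),
$$\|R\|^2\leq \frac{\tr P}{16nT}\leq\frac1{16}.$$
This proves the first assertion. The determinant of $\MM$ is at least that of its symmetric part, which is positive definite. That symmetric part is at least $I+S$, where $S=P/(4T)+(R+R^t)/2$. Since $\log(1+t)\geq t-t^2$ for $t\geq-1/2$, and $\|P\|^2\leq T\tr P$, we get
$$\log\det\MM\geq \tr S-\|S\|^2\geq\frac{\tr P}{4T}-\frac{\|P\|^2}{8T^2}-2\|R\|^2\geq\frac{\tr P}{16T}.$$
If $\tr P=0$, then $P=R=0$.
\end{proof}

Now let $X$ be as in Claim 1. For $h\in\HH(X)$, $x\in X$ and $v\in S_xX$, set
\begin{equation}\label{rho}
\rho_h(x,v)=\sup_\xi\Big(b_\xi(x)-\varphi_h(\xi)+\log\langle u_\xi(x),v\rangle\Big),
\end{equation}
where $\xi$ runs over the points with $\langle u_\xi(x),v\rangle>0$. Define a vector field on $X$ by
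$$s_h(x)=n\int_{S_xX}\rho_h(x,v)\,v\,d\nu(v).$$
The function $\exp\rho_h(x,\cdot)$ is the support function of the convex hull of the vectors $\nabla\exp(b_\xi-\varphi_h(\xi))$ in $T_xX$. Without the logarithm, $s_h(x)$ would be the Steiner point of this body.

Since $\varphi_h$ is bounded, the supremum in (\ref{rho}) only involves those $\xi$ for which $\langle u_\xi(x),v\rangle$ stays away from zero, locally uniformly. Hence it is attained, by semicontinuity, and $\rho_h$ is locally Lipschitz in $(x,v)$. Also $\|\rho_h-\rho_{h'}\|\leq\|h-h'\|$, so (\ref{bessel}) gives
\begin{equation}\label{lip}
|s_h(x)-s_{h'}(x)|\leq\sqrt n\,\|h-h'\|.
\end{equation}

Given $h$ and $x$, choose a maximizer $\xi$ for each $v$, in a measurable way. Write $u=u_\xi(x)$ and $\cos\theta=\langle u,v\rangle$. Extend $v$ by parallel transport along the geodesics through $x$. Let $m(v)$ be the gradient at $x$ of the expression in (\ref{rho}), with $\xi$ held fixed. Then
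\begin{equation}\label{m}
m(v)=u+\frac{U_uv}{\cos\theta}=\frac{v+Ev}{\cos\theta},\qquad\text{where } E=u\otimes u+U_u-I .
\end{equation}
The curvature bounds say that $Eu=0$ and $0\leq E\leq\epsilon_nI$. As in Lemma \ref{det}, we put $\MM=n\int v\otimes m(v)\,d\nu$.

\begin{Lem}\label{ball}
Suppose that $\|h-d_{x_0}\|\leq3/2$. Let $\BB$ be the closed ball of radius $L=3+\frac12\log 2n$ about $x_0$.
\begin{enumerate}
\item[(i)] At each $x\in\BB$, the map $m$ satisfies (\ref{cond}) with $T=2e^9n$.
\item[(ii)] The field $s_h$ has a zero in $\BB$, and none outside $\BB$.
\end{enumerate}
\end{Lem}

\begin{proof}
(i) For $x\in\BB$ we have $|b_\xi(x)-\varphi_h(\xi)|\leq L+3/2$ for all $\xi$. Comparing a maximizer with the point for which $u_\xi(x)=v$, we find that $\sec\theta\leq e^{2L+3}=T$. By (\ref{m}), we may take $a=\sec\theta-1$ and $r=\sec\theta\,Ev$. Then $\langle r,v\rangle\geq0$, and
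$$|r|^2\leq\epsilon_n^2\tan^2\theta=\epsilon_n^2(\sec\theta+1)a\leq2T\epsilon_n^2\,a .$$
Condition (\ref{cond}) follows, because $32nT^2\epsilon_n^2=128e^{18}\cdot10^{-10}<1$.

(ii) Let $l=d(x,x_0)\geq L$, and let $w$ be the gradient of $d_{x_0}$ at $x$. It is enough to show that $\langle s_h(x),w\rangle>0$. Put $t=\langle v,w\rangle$. If $t>0$, the point with $u_\xi(x)=w$ gives
$$\rho_h(x,v)\geq l-3/2+\log t .$$
Suppose that $t\leq0$. For any $\xi$, let $\alpha$ be the angle between $u_\xi(x)$ and $w$. Comparison with the hyperbolic plane gives
$$\exp\big(b_\xi(x_0)-b_\xi(x)\big)\geq\cosh l-\sinh l\cos\alpha .$$
If $\cos\alpha<0$, the right side is at least $1$. If $\cos\alpha\geq0$, it is at least $\sin\alpha$, and $\langle u_\xi(x),v\rangle\leq\sin\alpha$. In both cases it is at least $\langle u_\xi(x),v\rangle$. Hence $\rho_h(x,v)\leq3/2$.

Let $\mu=\int|t|\,d\nu$, and recall that $\mu\geq\sqrt{2/(\pi n)}>(2n)^{-1/2}$. The two estimates and the convexity of $t\log t$ yield
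$$\langle s_h(x),w\rangle\geq\frac n2\int|t|\,(l-3+\log|t|)\,d\nu\geq\frac{n\mu}2\,(l-3+\log\mu)>0 .\qedhere$$
\end{proof}

Keep the hypothesis of Lemma \ref{ball}. Let $\sigma$ be a unit speed geodesic in $\BB$, and let $v$ be parallel along $\sigma$. The Lipschitz function $t\mapsto\rho_h(\sigma(t),v)$ is touched from below, at each $t$, by the term of (\ref{rho}) given by a maximizer. Wherever its derivative exists, it therefore equals $\langle m(v),\sigma'\rangle$. Integrating over $v$ and applying Lemma \ref{det}, we get
\begin{equation}\label{mono}
\frac d{dt}\langle s_h(\sigma(t)),\sigma'(t)\rangle=\langle\MM\sigma',\sigma'\rangle\geq\frac12\quad\text{for almost every } t.
\end{equation}
So $s_h$ has exactly one zero. In view of Theorem \ref{hull}, we can make the following definition.

\begin{Def}
For $h\in\HH(X)$, let $c(h)$ be the unique zero of $s_{\bar h}$.
\end{Def}

We now check the four properties.

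\vskip 10pt

\noindent{\bf Property (1):} The map $c$ is $\Isom(X)$-equivariant.

\begin{proof}
The map $h\mapsto\bar h$ is equivariant, and (\ref{rho}) does not depend on the basepoint.
\end{proof}

\noindent{\bf Property (2):} We have $c(d_x)=x$.

\begin{proof}
If $h=d_x$, then $\bar h=h$ and $\varphi_h(\xi)=b_\xi(x)$. Thus $\rho_h(x,\cdot)=0$, and $s_h(x)=0$.
\end{proof}

\noindent{\bf Property (3):} The map $c$ is locally Lipschitz.

\begin{proof}
Given $h_0$, take $x_0$ with $\|\bar h_0-d_{x_0}\|\leq1.4$. If $h$ and $h'$ are within $0.1$ of $h_0$, then Lemma \ref{ball} applies to $\bar h$ and $\bar h'$ with this same $x_0$. Integrating (\ref{mono}) from $c(h)$ to $c(h')$ and using (\ref{lip}), we obtain
$$\tfrac12\,d(c(h),c(h'))\leq|s_{\bar h}(c(h'))|\leq\sqrt n\,\|h-h'\| .\qedhere$$
\end{proof}

\noindent{\bf Property (4):} If $z\mapsto h_z$ is $1$-Lipschitz and $F(z)=c(h_z)$, then at almost every point $|\Jac F|\leq1$, with equality only if $dF$ is an isometry.

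\begin{proof}
We may replace $h_z$ by $\bar h_z$. Trivialize $TX$ by a smooth orthonormal frame, and put $\varrho(z,v)=\rho_{h_z}(F(z),v)$. This function is locally Lipschitz, and
\begin{equation}\label{zero}
\int\varrho(z,v)\,v\,d\nu(v)=0\quad\text{for all } z.
\end{equation}
By the theorems of Rademacher and Fubini, almost every $z$ has the following property: $F$ is differentiable at $z$, and $\varrho$ is differentiable at $(z,v)$ for almost every $v$. Fix such a $z$. The property survives a smooth change of frame, so we may assume that the frame is parallel at $F(z)$.

Let $\xi$ be the maximizer chosen for $v$ at $F(z)$. The function $z'\mapsto\varphi_{h_{z'}}(\xi)$ is $1$-Lipschitz. Using this same $\xi$ as a competitor at $z'=\exp_z\tau$, we get
$$\varrho(z',v)-\varrho(z,v)\geq\langle m(v),dF(\tau)\rangle-|\tau|+o(|\tau|).$$
Hence the vector $p(v)=dF^{\,t}m(v)-\nabla_z\varrho(z,v)$ has norm at most $1$. Differentiating (\ref{zero}) gives
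\begin{equation}\label{key}
\MM\circ dF=A,\qquad\text{where } A=n\int v\otimes p(v)\,d\nu .
\end{equation}
It follows that
\begin{equation}\label{chain}
|\Jac F|=\frac{|\det A|}{\det\MM}\leq|\det A|\leq\Big(\frac{\|A\|^2}n\Big)^{n/2}\leq\Big(\int|p|^2d\nu\Big)^{n/2}\leq1 .
\end{equation}
The first inequality comes from Lemmas \ref{det} and \ref{ball}(i). The second is the arithmetic-geometric mean inequality, and the third is (\ref{bessel}). If equality holds throughout, then $\MM=I$ and $A$ is an isometry, so $dF$ is an isometry.
\end{proof}

The derivation of (\ref{key}), and of the bound $\|A\|^2\leq n$, is valid for a domain of any dimension. In constant curvature $E=0$, so $\MM$ is symmetric and $\MM\geq I$. Then $\|dF\|^2\leq\|A\|^2\leq n$, which is ($4'$). This proves Claim 1.

\subsection{Symmetric spaces}

Let $X=G/K$ be as in Claim 2, with $n=\dim X$ and Cartan decomposition $\mathfrak g=\mathfrak k\oplus\mathfrak p$. We choose a complex representation $V$ of $G$, and an orbit $\mathcal F\subset\mathbb P(V)$, as follows.

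\begin{itemize}
\item If $G$ is complex, we take it simply connected. Let $V$ be the irreducible holomorphic representation whose highest weight is half the sum of the positive roots. Let $\mathcal F$ be the orbit of the highest weight line, and set $l=4$.
\item If $G=SL_m(\mathbb H)$, let $V=\mathbb C^{2m}$, $\mathcal F=\mathbb P(V)$ and $l=4m$.
\end{itemize}

Give $V$ a $K$-invariant Hermitian product for which $\mathfrak p$ acts by Hermitian operators. Choose a unit vector $y_\xi$ in each line $\xi\in\mathcal F$. In both cases, the following standard facts hold.

\begin{itemize}
\item The group $K$ is transitive on $\mathcal F$. Its invariant probability measure $\lambda$ satisfies $d(g_*\lambda)/d\lambda\,(\xi)=|g^{-1}y_\xi|^{-l}$.
\item For some constant $a>0$, we have $\log|g^{-1}y_\xi|=a\,b_\xi(go)$, where $b_\xi$ is a Busemann function. We define $\varphi_h$ on $\mathcal F$ using these functions.
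\item The span $V_k$ of the vectors $y_\xi^k=y_\xi^{\otimes k}$ is irreducible under $K$.
\end{itemize}

Let $D=\dim V_k$. Let $\mathcal P$ be the space of positive Hermitian operators on $V_k$, with the metric $\|Q^{-1/2}\dot QQ^{-1/2}\|$. It is non-positively curved, and $\iota(go)=gg^*$ is a homothety from $X$ onto a totally geodesic submanifold of $\mathcal P$. The nearest point projection $\pi:\mathcal P\to\iota(X)$ is $1$-Lipschitz and $G$-equivariant.

\begin{Def}
For $h\in\HH(X)$, set
$$Q(h)=D\int_{\mathcal F}e^{-(2k+l)a\varphi_h(\xi)}\,y_\xi^k(y_\xi^k)^*\,d\lambda(\xi),\qquad c_k(h)=\iota^{-1}\pi\big(Q(h)\big).$$
\end{Def}

\noindent{\bf Properties (1) and (2):} The map $c_k$ is $G$-equivariant, and $c_k(d_x)=x$.

\begin{proof}
We have $a\varphi_{gh}(g\xi)=a\varphi_h(\xi)-\log|gy_\xi|$. Substitute $g\xi$ for $\xi$ in the integral defining $Q(gh)$. The exponential contributes a factor $|gy_\xi|^{2k+l}$, the normalization of the vector contributes $|gy_\xi|^{-2k}$, and the measure contributes $|gy_\xi|^{-l}$. Hence $Q(gh)=gQ(h)g^*$. Finally, $Q(d_o)=I$ by Schur's lemma.
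\end{proof}

\noindent{\bf Properties (3) and ($\mathbf{4'}$), up to an error:} Let $n_k=n(1+l/2k)^2$. Then $c_k$ is $\sqrt{n_k}$-Lipschitz, and $F(z)=c_k(h_z)$ satisfies $\|dF\|^2\leq n_k$ almost everywhere.

\begin{proof}
We first bound the ratio of the homothety $\iota$ from below. For $w\in\mathfrak p=T_oX$ we have $d\iota(w)=2w$, and
\begin{equation}\label{ratio}
\begin{split}
\|d\iota(w)\|^2&=4D\int|wy_\xi^k|^2\,d\lambda\geq4D\int\langle wy_\xi^k,y_\xi^k\rangle^2\,d\lambda\\
&=4Dk^2a^2\int db_\xi(w)^2\,d\lambda=\frac{4Dk^2a^2}n\,|w|^2 .
\end{split}
\end{equation}
The first equality uses $Q(d_o)=I$, and the last uses the irreducibility of $\mathfrak p$ under $K$.

Next, write $Q=Q(h)$, and consider the operator valued measure
$$d\Pi(\xi)=D\,e^{-(2k+l)a\varphi_h(\xi)}\,Q^{-1/2}y_\xi^k(y_\xi^k)^*Q^{-1/2}\,d\lambda(\xi).$$
It is positive, with total mass $I$. So $\tr(d\Pi(\xi)\,d\Pi(\eta))$ is a positive measure on $\mathcal F\times\mathcal F$, and both of its marginals are $\tr d\Pi$. A variation $\dot\varphi$ of $\varphi_h$ gives $Q^{-1/2}\dot QQ^{-1/2}=-(2k+l)a\int\dot\varphi\,d\Pi$. By the Cauchy--Schwarz inequality,
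\begin{equation}\label{povm}
\|Q^{-1/2}\dot QQ^{-1/2}\|^2\leq(2k+l)^2a^2\int\dot\varphi^2\,\tr d\Pi .
\end{equation}
The measure $\tr d\Pi$ has total mass $D$. Applying (\ref{povm}) along the segment from $\varphi_h$ to $\varphi_{h'}$, and using (\ref{ratio}), we obtain the Lipschitz bound.

For almost every $z$, the $1$-Lipschitz function $z\mapsto\varphi_{h_z}(\xi)$ is differentiable at $z$ for almost every $\xi$. Sum (\ref{povm}) over an orthonormal basis of tangent vectors at such a point. The measure $\Pi$ is the same for all of them, and the terms $\dot\varphi(\xi)^2$ add up to at most $1$. The sum is thus at most $(2k+l)^2a^2D$. Dividing by the constant in (\ref{ratio}) gives $\|dF\|^2\leq n_k$.
\end{proof}

The maps $c_k$ are uniformly Lipschitz and send $d_o$ to $o$. Let $c$ be their pointwise limit along a non-principal ultrafilter. It satisfies (1), (2) and (3). Given $z\mapsto h_z$, a subsequence of the maps $c_k(h_z)$ converges locally uniformly to $F(z)=c(h_z)$. By lower semicontinuity of the energy, $\int_B\|dF\|^2\leq n\Vol(B)$ for every small ball $B$. This gives ($4'$), and proves Claim 2. The proof of the Main Theorem is complete.

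\section{Applications}

We give four applications. The third is the only one that calls for a new construction.

\subsection{Marked length spectrum rigidity}

\begin{Cor}\label{mls}
Let $M$ satisfy condition (a), and let $N$ be any closed negatively curved manifold. A homotopy equivalence $f:N\to M$ which preserves the marked length spectrum is homotopic to an isometry.
\end{Cor}

\begin{proof}
Since $M$ is strictly $1/4$-pinched, the Anosov splitting of its geodesic flow is $C^1$ \cite{HP}. Hamenst\"adt \cite{Ha} proved that two closed negatively curved manifolds with the same marked length spectrum have the same volume, provided that one of them has a $C^1$ Anosov splitting. So we are in the equality case of the Main Theorem, with $|\deg f|=1$.
\end{proof}

Non-orientable manifolds are handled by passing to double covers, as in the proof of Theorem \ref{formal}. If one assumes that the volumes agree, the conclusion holds for both (a) and (b), with no condition on the curvature of $N$.

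\subsection{Minimal fillings}

Gromov \cite{Gr} introduced the problem of minimizing volume among the manifolds with given lower bounds on their boundary distances.

\begin{Cor}
Let $X$ be a complete simply connected manifold satisfying (a) or (b), and let $\Omega\subset X$ be a compact domain with smooth boundary. Let $Z$ be a compact Riemannian manifold with $\partial Z=\partial\Omega$ as oriented manifolds, such that $d_Z\geq d_X$ on the boundary. Then $\Vol(Z)\geq\Vol(\Omega)$. Equality holds only if $Z$ is isometric to $\Omega$ by a map fixing the boundary.
\end{Cor}

\begin{proof}
Apply (\ref{ext}) with $Y=\partial Z$ and $C=0$, and put $F(z)=c(h_z)$. By property (2), $F$ is the identity on the boundary. It therefore has degree $1$ over the interior of $\Omega$, and degree $0$ outside $\Omega$. Thus $\Vol(\Omega)=\int_Z\Jac F\leq\Vol(Z)$. If equality holds, Theorem \ref{resh} shows that $F$ is an orientation preserving local isometry on the interior of $Z$. Counting preimages, it maps the interior of $Z$ bijectively onto that of $\Omega$.
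\end{proof}

Burago and Ivanov \cite{BI2} proved this for small perturbations of a hyperbolic metric on a given domain, and Ruan \cite{Ru} did the same for the other rank one spaces. In their results the perturbation must be small with several derivatives, to an extent that depends on the domain. The weaker property of boundary rigidity was already known for strictly convex domains in non-positive curvature \cite{SUV}.

\subsection{Arbitrary negative curvature}

Pinching can be dropped if the two metrics are uniformly close.

\begin{Thm}\label{local}
Let $(M,g_0)$ be closed and negatively curved. There is $\eta>0$ with the following property. If a Riemannian metric $g$ satisfies $(1-\eta)g_0\leq g\leq(1+\eta)g_0$ and $\ell_g\geq\ell_{g_0}$, then $\Vol(g)\geq\Vol(g_0)$. Equality holds only if $g$ and $g_0$ are isometric by a map homotopic to the identity.
\end{Thm}

\begin{proof}
Let $X$ be the universal cover of $(M,g_0)$. We first construct a $\pi_1(M)$-equivariant center on a small neighborhood of $\{d_x\}$ in $\HH(X)$.

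The operator $U_v$ is continuous in $v$ and positive on $v^\perp$. Along the geodesic flow it satisfies $\dot U=R-U^2$, where $R_v$ is the negative of the Jacobi operator. Thus, on $v^\perp$,
$$(U^{-1})^{\textstyle\cdot}=I-U^{-1}RU^{-1},\qquad R>0 .$$
Fix a small $\kappa>0$. Choose on the unit tangent bundle of $M$ a smooth field $C_v$ of symmetric operators, with $C_vv=0$, such that $C$ and $\dot C$ are within $\kappa$ of $U^{-1}$ and $(U^{-1})^{\textstyle\cdot}$. To obtain one, approximate $U^{-1}$ uniformly by a smooth field, and average over a short time of the flow.

Define $\rho_h$, $s_h$ and $m$ as in Section 3.1, but replace the term $\log\langle u,v\rangle$ in (\ref{rho}) by $-\frac12\langle C_vu,u\rangle$. Write $u=\cos\theta\,v+q$ with $q\perp v$. Let $L$ be small, and put $\delta=L/(8\sqrt n)$. Suppose that $\|h-d_{x_0}\|\leq\delta$ and that $x$ lies in the ball $\BB$ of radius $L$ about $x_0$. Then $|b_\xi(x)-\varphi_h(\xi)|\leq2L$, so the supremum only involves points with $|q|=O(\sqrt L)$. As before, it is attained, $\rho_h$ is locally Lipschitz, and (\ref{lip}) holds. In place of (\ref{m}) we have
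$$\langle m,w\rangle=\langle u,w\rangle-\langle C_vq,U_uw\rangle-\tfrac12\langle(\nabla_wC)_vq,q\rangle,$$
where $\nabla$ is the horizontal derivative. Write $m=(1+a)v+r$ with $r\perp v$. Since $U_uv=-U_uq/\cos\theta$, we find
\begin{align*}
a&=\cos\theta-1+\frac{\langle C_vq,U_uq\rangle}{\cos\theta}-\tfrac12\langle\dot C_vq,q\rangle\\
&=\tfrac12\langle R_vU_v^{-1}q,U_v^{-1}q\rangle+\big(O(\kappa)+o(1)\big)|q|^2 .
\end{align*}
Similarly, $r$ differs by $O(|q|^2)$ from the component of $q-U_uC_vq$ orthogonal to $v$, so $|r|\leq(O(\kappa)+o(1))|q|$. Here the constants in $O(\kappa)$ depend only on $g_0$, and $o(1)$ tends to zero with $L$ once $C$ is fixed. Choosing first $\kappa$ and then $L$ small, we obtain (\ref{cond}) with $T=1$. Hence (\ref{mono}) holds on $\BB$.

We have $|\rho_h(x_0,\cdot)|\leq\delta$, so $|s_h(x_0)|\leq L/8$. By (\ref{mono}), $s_h$ has exactly one zero $c(h)$ in $\BB$, and it lies within $L/4$ of $x_0$. Any two admissible points $x_0$ are within $2\delta\leq L/4$ of each other, so $c(h)$ does not depend on $x_0$. The proofs of Properties (1)--(4) in Section 3.1 now apply, with $h$ in place of $\bar h$, on the set where $\|h-d_{x_0}\|<\delta$ for some $x_0$.

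It remains to show that, when $\eta$ is small, the distances on the universal cover satisfy
\begin{equation}\label{small}
d_{g_0}\leq d_g+\delta .
\end{equation}
For then (\ref{ext}), with $j$ the identity, gives $\|h_z-d_z\|\leq\delta/2$, and the proof of Theorem \ref{formal} applies.

The inequality (\ref{small}) is clear for points with $d_{g_0}\leq1$. Fix $\epsilon>0$. By transitivity of the geodesic flow and compactness, there is $t_0$ with the following property. Any $g_0$-geodesic segment $\sigma$ can be completed to a closed pseudo-orbit by adding a segment of length $t\in[1,t_0]$ and two jumps of size at most $\epsilon$. Suppose that $\sigma$ has length $d_{g_0}\geq1$. By the Anosov closing lemma, the class $\gamma$ of the resulting loop satisfies $\ell_{g_0}(\gamma)\geq d_{g_0}+t-C_0\epsilon$, with $C_0$ depending only on $g_0$. Replacing $\sigma$ by a shortest $g$-path in its homotopy class, we get
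$$d_{g_0}+t-C_0\epsilon\leq\ell_{g_0}(\gamma)\leq\ell_g(\gamma)\leq d_g+(1+\eta)(t+2\epsilon).$$
Choosing first $\epsilon$ and then $\eta$ small gives (\ref{small}).
\end{proof}

\subsection{The remaining symmetric spaces}

For the other real forms, the method gives an explicit constant which is not sharp.

\begin{Cor}
Let $M^n$ be any closed locally symmetric space of non-compact type, and let $G$ be the isometry group of its universal cover. Every short map $f:N^n\to M^n$ from a closed Riemannian manifold satisfies
$$|\deg f|\cdot\Vol(M)\leq\Big(\frac{\dim G}n\Big)^{n/2}\Vol(N).$$
\end{Cor}

\begin{proof}
An irreducible factor $X_i=G_i/K_i$ which is not of complex type is totally geodesic in the symmetric space of the complexification of $G_i$. That space has dimension $\dim G_i$. Extend $h\in\HH(X_i)$ to it by the formula $\inf_{y\in X_i}(h(y)+d(y,\cdot))$, apply the center of Claim 2, and project back to $X_i$. Taking the product over all factors, we obtain a map satisfying (1)--(3) for which $\|dF\|^2\leq\dim G$. Now argue as in Theorem \ref{formal}.
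\end{proof}

\section{Concluding remarks}

The Burns--Katok conjecture is not settled here in full. It would follow from a positive answer to the first question below.

\vskip 5pt

\noindent{\bf Question:} Does the universal cover of every closed negatively curved manifold have a center?

\vskip 5pt

Theorem \ref{local} provides a center near the functions $d_x$, and Theorem \ref{hull} reduces the problem to a bounded neighborhood of them. Pinching was used only to bridge the gap between these two neighborhoods. We have not tried to optimize $\epsilon_n$.

\vskip 5pt

\noindent{\bf Question:} Does every symmetric space of non-compact type have a center satisfying ($4'$)?

\vskip 5pt

Our proof needs $K$ to act transitively on a complex flag manifold. This fails, for instance, for $SL_m(\mathbb R)$.

Finally, both constructions require the functions $\varphi_h$ to be bounded. Shortness guarantees this, but an upper bound on volume entropy does not. So our results do not answer the following:

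\vskip 5pt

\noindent{\bf Question:} Does the locally symmetric metric minimize the volume entropy, among metrics of the same volume, on a closed manifold modelled on $G/K$ with $G$ a complex simple Lie group?

\end{document}
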